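\documentclass[11pt, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
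\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OGr}{OGr}

\begin{document}

\title{Morava $E$-theory and nonruled divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use Gromov--Witten theory with values in Morava $E$-theory of large height to give a criterion for a smooth divisor in a projective variety to be nonruled. The criterion places no bound on the dimension or the Fano index. As applications, we prove the irrationality of every smooth odd-dimensional section of degree at least three of any smooth projective variety without $2$-torsion in its cohomology, and of very general spin Gushel--Mukai varieties of dimension at most six.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KP}, Kuznetsov and Perry described derived categories of quadratic sections and used them to make predictions about rationality, notably for quadratic sections of the spinor tenfold. The purpose of this paper is to give an obstruction to rationality for sections of an essentially arbitrary ambient variety, and to apply it both to their examples and to sections of higher degree.

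\subsection{Background}

A variety is \emph{ruled} if it is birational to a product $B\times\bP^1$. A \emph{conic bundle} is a morphism whose general fiber is $\bP^1$. Rational varieties of positive dimension are ruled, and ruled varieties are birational to conic bundles.

The predictions in \cite{KP} rest on the principle that the derived category of a rational $n$-fold is built from pieces of dimension at most $n-2$. Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY} proved a version of this principle for quantum cohomology, using the blowup formula of Iritani \cite{Iritani}. Their theory has since reached some fivefolds: all smooth $(2,3)$ complete intersections in $\bP^7$ \cite{CKK} and all smooth quartics in $\bP^6$ \cite{BGKM} are irrational. To apply it one has to control all possible blowup centers, which becomes harder as the dimension grows.

In high dimension, the main tool for Fano varieties of large index is degeneration, which gives results about very general members of a family. Very general hypersurfaces of degree at least four are now known to be stably irrational in every dimension \cite{Hotchkiss, BBPZ}. Koll\'ar's reduction to positive characteristic shows that they are nonruled when the degree is at least about two thirds of the dimension \cite{Kollar95, Fiammengo}.

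\subsection{Nonruled divisors}

Our main result says that a ruling of a divisor forces the ambient variety to contain rational curves meeting the divisor in small degree.

\begin{theorem}\label{thm:criterion}
Let $X$ be a smooth connected nef divisor in a smooth complex projective variety $Y$, and let $p$ be a prime. Assume that:
\begin{enumerate}
\item $H^*(Y,\bZ)$ has no $p$-torsion;
\item the restriction $H^{2i}(Y,\bZ_{(p)})\to H^{2i}(X,\bZ_{(p)})$ is surjective for all $i$;
\item $X\cdot C\ge p$ for every rational curve $C\subset Y$ through a general point of $X$.
\end{enumerate}
Then $X$ is not ruled. If $p$ is odd, then $X$ is not birational to a conic bundle.
\end{theorem}

This can be viewed as a birational counterpart of the extension theorems for fibrations of ample divisors that go back to Sommese \cite{Sommese}. Condition (2) looks restrictive, but it can often be arranged by blowing up $Y$.

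\subsection{Hypersurface sections}

A single blowup gives the following consequence.

\begin{theorem}\label{thm:sections}
Let $Y$ be a smooth complex projective variety of dimension $n+1\ge4$, and let $p$ be a prime such that $H^*(Y,\bZ)$ has no $p$-torsion. Let $L_1,\dots,L_d$ be very ample line bundles with $d>p$, and let $X\in|L_1\otimes\dots\otimes L_d|$ be smooth. If $n$ is even, assume that $X$ is very general. Then $X$ is not ruled. If $p$ is odd, then $X$ is not birational to a conic bundle.
\end{theorem}

Suppose for instance that $Y$ is a Grassmannian, any other rational homogeneous space, or a smooth toric variety, in any projective embedding. Then \emph{every} smooth odd-dimensional section of $Y$ of degree $d\ge3$ is irrational, and for $d\ge 4$ none is birational to a conic bundle. The same proof covers double covers of projective spaces (Corollary~\ref{cor:double}).

The bounds on $d$ are sharp. Gushel--Mukai fivefolds are rational quadratic sections of $\Gr(2,5)$ \cite[Proposition~4.2]{DK}, and cubic threefolds are birational to conic bundles. Rational cubic fourfolds show that some hypothesis on $X$ is needed for even $n$, and the cubics of \cite{TZ} show that one cannot conclude stable irrationality. We do not decide whether ``very general'' can be dropped for even $n$ and $d\ge4$.

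\subsection{Spin Gushel--Mukai varieties}

The general spin Gushel--Mukai (GM) variety of dimension $n$, in the sense of \cite{KP}, is the intersection of the spinor tenfold $\OGr_+(5,10)\subset\bP^{15}$ with $9-n$ hyperplanes and a quadric. Theorem~\ref{thm:sections} says nothing about quadratic sections, but a different blowup brings these varieties within the scope of Theorem~\ref{thm:criterion}.

\begin{theorem}\label{thm:spin}
A very general spin GM variety of dimension $4$, $5$, or $6$ is not ruled.
\end{theorem}

Irrationality in dimension $5$ was predicted in \cite{KP}. That case is of the Calabi--Yau type considered in \cite[Chapter~5]{CKK}, whereas the sixfolds lie outside the range of the criteria given there.

\subsection{The role of large height}

Consider maps $\bP^1\to Y$ of class $\beta$ that send $\infty$ to a fixed point of $X$. Such a map lands in $X$ if and only if $X\cdot\beta$ equations vanish. Under rotation of $\bP^1$ these equations have weights $1,2,\dots,X\cdot\beta$. In Morava $E$-theory of height $h$, modulo the maximal ideal, the Euler class of weight $p^a$ vanishes to order $p^{ah}$ in the rotation parameter $z$. Condition (3) ensures that the equations contain a higher power of $p$ than any stabilizer does. For large $h$, this one equation cancels all the poles of an equivariant integral. On the other hand, we show that a ruling of $X$ always produces a pole.

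Several ingredients are borrowed. The use of Morava theories to integrate over orbifold moduli spaces comes from Abouzaid--Blumberg \cite{AB} and Abouzaid--McLean--Smith \cite{AMS}; see also \cite{Yan}. Integrals over based maps appear in work of Braverman \cite{Braverman}. Section~\ref{sec:divisors} follows the pattern of quasimap wall-crossing \cite{CFK, Zhou}, and Section~\ref{sec:conic} uses the recursion of Givental and Brown \cite{Givental, Brown}. With rational coefficients, the birational invariance of symplectic uniruledness is due to Hu, Li, and Ruan \cite{HLR}.

\subsection{Conventions}

We work over $\bC$. Stacks are derived quotient stacks of finite type, and their cohomology is that of the underlying homotopy type. Fiber products and zero loci are derived. Stable maps have genus zero, and their moduli stacks carry the usual quasi-smooth structure. We write $\NE(M)\subset H_2(M,\bQ)$ for the monoid of classes of effective curves. Two rank one tori occur. One is denoted by $\Gm$ and the other by $T$, and the Euler classes of their standard characters are $z$ and $\lambda$, respectively.

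\subsection{Organization of the paper}

In \S\ref{sec:prelim} we define the generating series used throughout. In \S\ref{sec:divisors} we prove that these series, suitably normalized, have no poles for a divisor as in Theorem~\ref{thm:criterion}. In \S\ref{sec:conic} we produce a pole from a conic bundle. In \S\ref{sec:applications} we deduce the three theorems above. Appendix~\ref{appendix} contains the construction of Gysin maps.

\section{Preliminaries}\label{sec:prelim}

In this section we fix the cohomology theory, list the properties of integration that we need, and introduce the series $S_t(b)$.

\subsection{Coefficients}

Fix a prime $p$ and a height $h\ge1$. Put $q=p^h$ and $\bk=\overline{\mathbf{F}}_p$. Let $E$ be the Morava $E$-theory of the formal group of height $h$ over $\bk$. It is an even periodic $K(h)$-local $E_\infty$-ring, and $E_0=W(\bk)[[u_1,\dots,u_{h-1}]]$ is local with maximal ideal $\fm$. By \cite[\S8]{BSY}, $E$ admits a periodic complex orientation which is a map of $E_\infty$-rings, and we fix one. Thus Euler classes $e(V)$ have degree zero. We write $-_F$ for subtraction in the formal group law and $[i]$ for multiplication by $i$. For $i\neq0$,
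\begin{equation}\label{eq:order}
[i]z\equiv(\text{unit})\cdot z^{q^{v_p(i)}}\pmod{\fm}.
\end{equation}

To \emph{localize} torus-equivariant cohomology at a set of characters means to invert their Euler classes in the spectrum of equivariant cochains, and then to $K(h)$-localize. Localizing the $T$-equivariant cochains of a point at $\lambda$ gives an even periodic $E_\infty$-ring $R$. The ring $R_0$ is the $\fm$-adic completion of $E_0[[\lambda]][\lambda^{-1}]$. It is flat over $\bZ_{(p)}$, and $R_0/\fm=\bk((\lambda))$.

Our integrals take values in the completion of $R_0((z))$. We call an element of this ring \emph{regular} if its reduction modulo $\fm$ lies in $\bk((\lambda))[[z]]$.

\subsection{Gysin maps}

Since $R$ is an $E_\infty$-ring, a finite \'etale cover $U\to M$ has a multiplicative norm $\Nm\colon R^0(U)\to R^0(M)$, compatible with composition and base change. The norm of $e(V)$ is the Euler class of the direct image of $V$, because the orientation is $E_\infty$. Norms satisfy the binomial formula
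\begin{equation}\label{eq:binomial}
\Nm(\alpha+\alpha')=\sum_k \mathrm{tr}_k\big(\Nm_{I^c}(\alpha)\Nm_I(\alpha')\big),
\end{equation}
where $\mathrm{tr}_k$ is the transfer from the cover of $M$ parameterizing $k$-element subsets $I$ of the fibers of $U$.

We call a morphism \emph{admissible} if it is proper, quasi-smooth, and of Deligne--Mumford type. The next proposition extends the standard formalism of virtual classes to our coefficients. It is proved in Appendix~\ref{appendix}.

\begin{proposition}\label{prop:gysin}
Every admissible morphism $g\colon M\to M'$ has a Gysin map $g_*\colon R^0(M)\to R^0(M')$, with the following properties.
\begin{enumerate}
\item Gysin maps are compatible with composition and base change, and satisfy the projection formula.
\item If $M$ is the zero locus of a section of a vector bundle $V$, then $g_*1=e(V)$. For a finite unramified morphism of smooth stacks, $g_*$ is the topological Gysin map.
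\item Let $U\to M$ be finite \'etale, let $g\colon F\to U$ be admissible, and let $g'\colon F'\to M$ be its Weil restriction, i.e.\ the fiberwise product. Then $g'_*\Nm(\alpha)=\Nm(g_*\alpha)$ for $\alpha\in R^0(F)$, where the first norm is taken along $F'\times_MU\to F'$.
\item Suppose $g$ is $\Gm$-equivariant and $M'$ is a smooth variety. Let $F\subset M$ be the fixed stack, with virtual normal bundle $\nu$. After localizing at $z$, we have $g_*\alpha=(g|_F)_*(\alpha/e(\nu))$.
\end{enumerate}
The same holds with $E$ in place of $R$, equivariantly for an auxiliary torus, and after localizing at any set of characters.
\end{proposition}

\begin{lemma}\label{lem:invertible}
Let a torus act on a separated Deligne--Mumford stack, let $V$ be an equivariant vector bundle, and let $\Sigma$ be a set of characters. Suppose that at every point, each weight of the connected stabilizer on $V$ is a nonzero rational multiple of the restriction of a character in $\Sigma$. Then $e(V)$ is invertible after localizing at $\Sigma$.
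\end{lemma}

\begin{proof}
There is a finite invariant stratification such that $V$ is filtered by line bundles on each stratum, and a positive power of each line bundle is a nonzero power of a character in $\Sigma$. By \eqref{eq:order}, these powers have invertible Euler classes. Hence so do the line bundles, as $y$ divides $[i]y$. Thus multiplication by $e(V)$ is invertible on the cohomology with supports in each stratum, and the lemma follows.
\end{proof}

\subsection{Generating series}

Let $M$ be a smooth projective variety and $x\in M$. A \emph{degree monoid} for $M$ is a commutative monoid $\Lambda$ with homomorphisms $\NE(M)\to\Lambda$ and $w\colon\Lambda\to\bN$, neither of which kills a nonzero element, such that the \emph{weight} $w$ has finite fibers. We use formal series in symbols $Q^\gamma$ for $\gamma\in\Lambda$, and say that $\gamma$ \emph{divides} $\gamma+\gamma'$. A series is regular if its coefficients are.

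An \emph{insertion} is a series $t=\sum_{\gamma\ne0}t_\gamma Q^\gamma$ with
\[
t_\gamma\in R^0(M\times B\Gm)=R^0(M)[[z]].
\]
We evaluate such a class at a marked point of a stable map using the image of the point and its tangent line. A \emph{colored stable map} is a stable map with a finite unordered set of marked points, each labeled by a nonzero element of $\Lambda$. Its \emph{class} is the sum of the curve class and the labels. We write $\Nm(t)$ for the norm, over the colored points, of the class that equals $t_\gamma$ at a point labeled $\gamma$.

Fix a line bundle $P$ on $M$, on which $T$ acts with nonzero weight. For a family of stable maps $C\to M$ with a marked point $\infty$, put
\[
\kappa=e\big(\mathrm{R}\Gamma(C,P(-\infty))\big)^{-1}.
\]
This is defined in $R$-cohomology, since $\lambda$ is a unit. If further curves are glued to $C$ along their own points $\infty$, then $\kappa$ is multiplied by the norm of their classes $\kappa$.

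\begin{definition}
Let $\cM_\gamma$ be the stack of colored stable maps of class $\gamma$ with two further marked points $0$ and $\infty$, where $\infty$ maps to $x$. Let $\psi$ be the Euler class of the cotangent line at $\infty$. For a series $b$ with coefficients in $R^0(M)[[z]]$, set
\begin{equation}\label{eq:S}
S^M_t(b)=b|_x+\sum_\gamma Q^\gamma\int_{\cM_\gamma}\frac{\kappa\,\Nm(t)\,b(0)}{z-_F\psi}.
\end{equation}
\end{definition}

\section{Regularity for divisors}\label{sec:divisors}

In this section we prove the following result.

\begin{proposition}\label{prop:regular}
Let $X\subset Y$ be a smooth nef divisor such that $H_2(X,\bQ)\to H_2(Y,\bQ)$ is injective. Let $x\in X$ be a point such that $X\cdot C\ge p$ for every rational curve $C\subset Y$ through $x$. Let $A$ be very ample on $Y$, and suppose $q\ge h^0(A)\,e_0$ for an integer $e_0$. If $P$, $t$, and $b$ are restricted from $Y$, then the coefficient of $Q^\gamma$ in
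\[
S^X_t(b)/S^X_t(1)
\]
is regular, provided that $A\cdot\beta\le e_0$ for all $\beta\in\NE(X)$ dividing $\gamma$.
\end{proposition}

We replace $\Lambda$ by $\NE(Y)\times\Lambda$, recording curve classes in the first factor and the given labels in the second. By the injectivity assumption, the original series is recovered by substitution. So it suffices to prove regularity for the terms whose first component has $A$-degree at most $e_0$. From now on $P$, $t$, and $b$ live on $Y$.

\subsection{Based maps}

Let $Z_\gamma$ be the stack of colored stable maps to $Y\times\bP^1$ of class $\gamma$ and of degree one over $\bP^1$, such that the fiber over $\infty$ is a single unmarked point mapping to $x$. The component dominating $\bP^1$ is the \emph{main component}. A \emph{tail} is a connected subcurve that is cut off by a node and does not contain the main component. Let $\Gm$ act on $\bP^1$ so that the tangent line at $0$ has class $z$.

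Embed $Y$ by $A$, with $x=(1:0:\dots:0)$. To a map of curve class $\beta$, associate the polynomials defining its main component, multiplied by a polynomial vanishing below each maximal tail to the order of its $A$-degree. This gives an equivariant morphism $\rho$ to the affine space $\bA_\beta$ of $h^0(A)$-tuples of polynomials, the first monic of degree $A\cdot\beta$ and the others of smaller degree; see \cite{Givental}. The weights on $\bA_\beta$ are $1,\dots,A\cdot\beta$, each with multiplicity $h^0(A)$.

In the absence of marked points $\rho$ is proper, since it is a base change of the morphism from the compact space of all such maps to the projective space of tuples. In general it becomes proper once we add the positions of the marked points in a symmetric power of $\bA^1$.

Whenever a stack has an admissible equivariant morphism $\rho$ to an affine space $\bA$ with positive weights, we set $\int\alpha=\rho_*\alpha/e(\bA)$. By Proposition~\ref{prop:gysin}(4), this is given by the fixed point formula. It is therefore independent of $\rho$ and compatible with Gysin maps.

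\subsection{Absorbing tails}

Let $\fM$ be the smooth stack of nodal genus zero curves with a degree one map to $\bP^1$ that is an isomorphism near $\infty$, with a \emph{degree} and a \emph{weight} in $\bN$ assigned to each component. We require each nonmain component with at most two nodes to have positive weight. There is one component of $\fM$, of finite type, for each total degree and weight. Each curve carries a canonical line bundle $\cL$ with the given degrees, trivialized at $\infty$. The spaces $H^0(\cL(-\infty))$ form a vector bundle $\cE$ on $\fM$. We work $\Gm$-equivariantly.

Let $\fM_j\subset\fM$ be the open substack on which all tails have weight at least $j$. There is a contraction $c_j\colon\fM\to\fM_j$. It removes the maximal tails of weight less than $j$, and adds their degrees and weights to the adjacent components.

Since $X$ is nef, there is a morphism $Z_\gamma\to\fM$ with $\cL=\cO(X)$, where the weight of a component is the weight of its class, including labels. Put
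\[
J_j(t)=\sum_\gamma Q^\gamma\int_{Z_\gamma}e(c_j^*\cE)\,\kappa\,\Nm(t).
\]
The zero locus of the section of $\cE$ induced by the equation of $X$ is the stack of based maps to $X$. So $J_1$ is an integral over maps to $X$. For $j>w(\gamma)$ all tails are contracted, and
\begin{equation}\label{eq:factorial}
e(c_j^*\cE)=\prod_{i=1}^{X\cdot\beta}[i]z.
\end{equation}
We write $J_\infty$ for the series obtained in this limit.

On $\fM_j$, a tail of weight exactly $j$ is irreducible. Indeed, otherwise its first component would have weight zero, and so would carry two tails of weight at least $j$. We call these tails \emph{leaves}. Let $\iota_k\colon\fB_k\to\fM_j$ be the stack of curves with an unordered choice of $k$ leaves. It is smooth, and $\iota_k$ is finite and unramified. Let $\cE_k$ be the bundle on $\fB_k$ of sections of $\cL(-\infty)$ on the curve with the chosen leaves removed.

At the node of a leaf of degree $m$, let $y$, $z'$, and $\psi'$ be the Euler classes of $\cL$, of the tangent line to the rest of the curve, and of the cotangent line to the leaf, respectively. Smoothing the node has Euler class $z'-_F\psi'$. Put
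\[
a=\prod_{i=1}^m(y+_F[i]\psi'),\qquad a'=\prod_{i=1}^m(y+_F[i]z'),\qquad \delta=\frac{a'-a}{z'-_F\psi'}.
\]
Note that $\delta$ is a power series in $y,z',\psi'$.

\begin{lemma}\label{lem:universal}
On $\fM_j$ we have
\[
e(c_{j+1}^*\cE)=\sum_{k\ge0}\iota_{k*}\big(e(\cE_k)\Nm(\delta)\big).
\]
\end{lemma}

\begin{proof}
Let $\fS_r\subset\fM_j$ be the stratum of curves with exactly $r$ leaves. We first compare the two sides on $\fS_r$. Filtering sections by their order of zero or pole at the nodes of the leaves gives
\[
e(c_{j+1}^*\cE)=e(\cE_r)\Nm(a'),\qquad e(\cE_k)=e(\cE_r)\Nm_{I^c}(a),
\]
where $I$ is the set of chosen leaves. By the self-intersection formula, the $k$-th summand restricts to
\[
e(\cE_r)\,\mathrm{tr}_k\big(\Nm_{I^c}(a)\Nm_I(a'-a)\big).
\]
So the two sides agree on $\fS_r$ by \eqref{eq:binomial}.

It remains to see that a class vanishing on all strata is zero. By the Gysin sequences and induction on $r$, it suffices to show that the Euler class of the normal bundle $\nu$ of $\fS_r$ is not a zero divisor for $r>0$. Up to homotopy, a leaf is determined by its degree and its tangent line at the node, and that line is arbitrary. Tensoring all $r$ of these lines by a common line has weight one on $\nu$. Hence $\bP(\nu)\simeq\fS'\times B\Gm$ for some stack $\fS'$, and $\nu$ pulls back to the product of a bundle $\nu'$ on $\fS'$ with the standard character. The sphere bundle of this product is $\bP(\nu')$. The cohomology of $\fS'\times B\Gm$ surjects onto that of $\bP(\nu')$ by the projective bundle theorem. So multiplication by $e(\nu)$ is injective on $\bP(\nu)$, and therefore on $\fS_r$.
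\end{proof}

\begin{lemma}\label{lem:wall}
For every insertion $t$ on $Y$ there is an insertion $t'$ on $Y$ with $J_1(t)=J_\infty(t')$. The coefficient $t'_\gamma$ depends only on the coefficients of $t$ at divisors of $\gamma$.
\end{lemma}

\begin{proof}
Consider the stack of colored stable maps to $Y$ of class $\gamma$ with one further marked point. Let $\mathrm{ev}$ be the evaluation at that point, and use the point to define $\kappa$, $y$, and $\psi'$. Regard $z'$ as the coordinate on $B\Gm$, and put
\[
\tau_j=\sum_{w(\gamma)=j}Q^\gamma\,\mathrm{ev}_*\big(\kappa\,\Nm(t)\,\delta\big).
\]
By stability, $\tau_j$ depends only on the terms of $t$ of weight less than $j$.

Now pull back Lemma~\ref{lem:universal} to $Z_\gamma$. The contraction $c_j$ does not change the curve near a node that survives. Therefore $Z_\gamma\times_{\fM_j}\fB_k$ is the stack of maps with $k$ chosen tails of weight $j$. Replace each chosen tail by a marked point labeled by its class. This exhibits the stack as a Weil restriction of the moduli of tails, over the cover of $Z_\gamma$ parameterizing $k$ chosen marked points of weight $j$. Under this description $\cE_k$ is the pullback of $c_j^*\cE$, and $\kappa\Nm(t)$ is the product of the corresponding class on the remaining curve with a norm over the tails.

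By Proposition~\ref{prop:gysin}(3), integrating over the tails inserts $\tau_j$ at the chosen points. Summing over $k$ and using \eqref{eq:binomial}, we get
\[
J_{j+1}(t)=J_j(t+\tau_j).
\]
The map $t\mapsto t+\tau_j$ is bijective and changes only terms of weight $j$. Applying the inverse maps for $j=1,2,\dots$ gives $t'$.
\end{proof}

\subsection{Cancellation of poles}

Let $S^\infty_t(b)$ be the series \eqref{eq:S} for $Y$, with the contribution of each curve class $\beta$ multiplied by \eqref{eq:factorial}. Let $G_t$ be the series $S^{\pt}_{t|_x}(1)$ for the point $x$, with $z$ replaced by $[-1]z$. It has constant term $1$.

\begin{lemma}\label{lem:poles}
The terms of $A$-degree at most $e_0$ in $G_t\,S^\infty_t(b)$ are regular.
\end{lemma}

\begin{proof}
Let $\bar Z_\gamma$ be the stack of colored stable maps to $Y\times\bP^1$, of degree one over $\bP^1$, with a further marked point over $0$ and one mapping to $(x,\infty)$, such that all components over $\infty$ are contracted. Thus the colored points are now allowed to reach $\infty$. Forgetting them is proper, so $\rho\colon\bar Z_\gamma\to\bA_\beta$ is proper on the part with curve class $\beta$.

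A $\Gm$-fixed map has constant main component, and possibly a tail over $0$ and a contracted tail over $\infty$. The fixed point formula therefore gives
\[
G_t\,S^\infty_t(b)=\sum_\gamma Q^\gamma\int_{\bar Z_\gamma}\Big(\prod_{i=1}^{X\cdot\beta}[i]z\Big)\kappa\,\Nm(t)\,b(0).
\]
If $\beta=0$, the stack is proper and the integral is regular. Suppose $\beta\ne0$ and the stack is nonempty. Then $X\cdot\beta\ge p$. Let $p^s$ be the largest power of $p$ with $p^s\le X\cdot\beta$.

We claim that if a nonzero point of the image of $\rho$ is fixed by $\mu_r$, then $pr\le X\cdot\beta$. If the main component is nonconstant, its map is $\mu_r$-invariant, so it covers a rational curve through $x$ at least $r$ times. If the main component is constant, the divisor recording the tails is $\mu_r$-invariant and is not supported at $0$. Then there are at least $r$ disjoint noncontracted tails attached at $x$, and each contains a rational curve through $x$. In both cases the claim follows, because $X$ is nef.

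In particular, no nonzero point of the image is fixed by $\mu_{p^s}$. Let $\bA'$ be the quotient of $\bA_\beta$ by the coordinate subspace with weights divisible by $p^s$. The image of $\rho$ is a closed cone meeting this subspace only at the origin, so it is finite over $\bA'$. We may thus compute the integral using $\bA'$, and find that it lies in
\[
\frac{[p^s]z}{e(\bA')}\,R_0[[z]].
\]
By \eqref{eq:order}, modulo $\fm$ the numerator vanishes to order $q^s$, and the denominator to order at most $h^0(A)\,e_0\,q^{s-1}\le q^s$.
\end{proof}

The case $\beta=0$ of this argument needs no hypotheses. We record it for later use.

\begin{corollary}\label{cor:point}
When the target is a point, $G_t\,S^{\pt}_t(b)$ is regular for all $t$ and $b$.
\end{corollary}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:regular}}]
Adjoin a free generator of weight one to $\Lambda$, with variable $\varepsilon$. Apply Lemma~\ref{lem:wall} to $t+\varepsilon b$. This gives an insertion $t'+\varepsilon b'+O(\varepsilon^2)$, in which $t'$ does not depend on $b$.

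The fixed maps in $Z_\gamma$ have constant main component, with everything else lying over $0$. The normal directions move the point $0$ and, if there is a tail, smooth its node. So the coefficients of $\varepsilon$ on the two sides of Lemma~\ref{lem:wall} are $S^X_t(b)/z$ and $S^\infty_{t'}(b')/z$.

By Lemma~\ref{lem:poles}, $G_{t'}S^X_t(b)$ is regular in the required degrees for every $b$. For $b=1$ this series has constant term $1$, so we may divide by it.
\end{proof}

\section{Poles from conic bundles}\label{sec:conic}

In this section we show that the regularity of Proposition~\ref{prop:regular} is incompatible with a ruling. No ambient variety is involved.

\begin{proposition}\label{prop:pole}
Let $X$ be a smooth projective variety with an ample line bundle $A$. Suppose $X$ is birational to a conic bundle that has a divisor of degree prime to $p$ on the general fiber, and let $x\in X$ be general. Then there are a power $P$ of $A$, a degree monoid $\Lambda$, and an element $f\in\Lambda$, all independent of $h$, with the following property. For every $h$ there exist $t$ and $b$ such that $S^X_t(b)/S^X_t(1)$ has a nonregular coefficient at a divisor of $f$.
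\end{proposition}

\subsection{A birational cobordism}

Choose a birational morphism $\pi\colon X'\to X$ from a smooth projective variety with a conic bundle $X'\to B$, where $B$ is projective. Let $f$ be the class of the general fiber, and let $D$ be a divisor on $X'$ with $D\cdot f$ prime to $p$. Choose a very ample line bundle $N$ on $X'$ such that
\begin{equation}\label{eq:minimal}
N\cdot C>N\cdot f\quad\text{for every curve $C\subset X'$ not contracted in $B$.}
\end{equation}
This is achieved by adding a large multiple of an ample class of $B$ to any very ample class.

\begin{lemma}
There is a smooth projective $T$-variety $W$ with fixed divisors $X$ and $X'$, whose normal bundles are $A^{-m}$ with weight $-1$ and $N$ with weight $1$, for some $m>0$. For general $x'\in X'$, an orbit closure $\ell\cong\bP^1$ joins $x'$ to $x=\pi(x')$. It is the only nontrivial orbit closure through either point.
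\end{lemma}

\begin{proof}
Choose $m$ and an injection $N\to\pi^*A^m$. The sections of $N$ become sections of $A^m$, and $X'$ is the blowup of their base ideal $I$. Take the $\bP^1$-bundle $\bP_X(\cO\oplus A^m)$ with its scaling action. Blow up the subscheme defined by $I$ in the section with normal bundle $A^m$. In the standard charts, the strict transform of this section is $X'$, and it has an open neighborhood isomorphic to the total space of $N$. The complement of the section is unchanged, and is the total space of $A^{-m}$. Now take an equivariant resolution that is an isomorphism over the smooth locus.
\end{proof}

We put $\Lambda=\NE(W)$, weighted by an ample class, and $P=A^{-m}$. We discard all monomials $Q^\beta$ for which $\beta$ does not divide $f$.

For $b\in E^0_T(W)$, define
\[
\Phi(b)=b|_x+\sum_{\beta\neq0}Q^\beta\int_{\overline{\cM}_{0,2}(W,\beta)_x}\frac{b(0)}{z-_F\psi},
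\]
where the subscript means that the marked point $\infty$ maps to $x$. Define $\Phi'(b)$ in the same way using $x'$. We regard both series modulo $\fm$, and put $\fo=\bk[[\lambda,z]]$.

By Lemma~\ref{lem:invertible}, the denominator is invertible after localizing at the characters of $T\times\Gm$ that are nontrivial on $\Gm$. None of their Euler classes is divisible by $\lambda$ in $\fo$. Setting $\lambda=0$ forgets the action of $T$, and then $x$ and $x'$ have the same class. This proves:

\begin{lemma}\label{lem:lambda}
The coefficients of $\Phi(b)$ and $\Phi'(b)$ lie in the fraction field of $\fo$. They have no pole along $\lambda=0$, and they agree there.
\end{lemma}

We extend $\Phi$ and $\Phi'$ linearly to combinations of classes $b$ with coefficients in $\fo[Q]$.

\subsection{Localization}

We evaluate these series by the fixed point formula for $T$. Call an irreducible component of a fixed stable map an \emph{edge} if it covers a nontrivial orbit closure.

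Let $F_\beta$ be the part of the fixed stack of $\overline{\cM}_{0,1}(W,\beta)\times_WX$ on which the marked point lies on an edge, and let $\nu$ be its virtual normal bundle. Define an insertion on $X$ by
\begin{equation}\label{eq:t}
t=\sum_\beta Q^\beta\,\mathrm{ev}_*\frac{1}{e(\nu)\,(z-_F\psi)},\qquad \mathrm{ev}\colon F_\beta\to X.
\end{equation}
Let $\hat b$ be the sum of $b|_X$ and the analogous series for maps with a second marked point, at which $b$ is inserted.

\begin{lemma}\label{lem:vertex}
We have $\Phi(b)=S^X_t(\hat b)$ modulo $\fm$. Likewise, $\Phi'(b)$ is a series \eqref{eq:S} for $X'$, with $P=N$ and an insertion independent of $b$.
\end{lemma}

\begin{proof}
The term $b|_x$ and the fixed maps for which $\infty$ lies on an edge together give $\hat b|_x$. For any other fixed map, let $C_0$ be the largest connected subcurve that contains $\infty$ and maps to $X$. The rest of the curve is attached to $C_0$ along edges. Labeling the attaching points by the classes of the attached curves makes $C_0$ a colored stable map to $X$. Its point $0$ is either the original point $0$ or the node leading to it.

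The corresponding fixed stack is the fiberwise product of the moduli of the attached curves over the moduli of $C_0$. Its virtual normal bundle is the sum of $\mathrm{R}\Gamma(C_0,P(-\infty))$, the bundles $\nu$, and the smoothings of the attaching nodes. Proposition~\ref{prop:gysin}(1) and (3) now give \eqref{eq:S}. The argument at $x'$ is the same.
\end{proof}

\begin{lemma}\label{lem:edge}
Let $b$ be a combination with coefficients in $\fo[Q]$. If the coefficients of $\Phi(b)$ and $\Phi'(b)$ vanish at all proper divisors of $\beta$, then their coefficients at $\beta$ lie in $\fo[z^{-1}]$.
\end{lemma}

\begin{proof}
First let $b\in E^0_T(W)$. If $\infty$ does not lie on an edge, then $\psi$ has $T$-weight zero. By Lemma~\ref{lem:invertible}, such maps contribute elements of $\fo[(\lambda z)^{-1}]$ to $\Phi(b)$.

Otherwise $\infty$ lies on a $j$-fold cover of $\ell$, and the rest of the curve is attached at $x'$. The $T$-quotient of the moduli stack of this cover is the classifying stack of a $j$-fold covering torus of $T$. Its cohomology is $E_0[[\theta]]$, where $\theta=\psi$ and $\lambda=[j]\theta$. Let $\sigma_j$ be the Gysin map from it to $BT$. The tangent line at the other end of the edge has class $\theta$. So the rest of the curve contributes $\Phi'(b)$, evaluated at $(\lambda,z)=([j]\theta,\theta)$. This evaluation is defined, because the denominators in the fixed point formula for $\Phi'$ are $\lambda$, $z$, and $[i]z+_F\lambda$ with $i>0$. Hence these maps contribute
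\[
Q^{j\ell}\,\sigma_j\left(\frac{u_j(\theta)\,\Phi'(b)([j]\theta,\theta)}{z-_F\theta}\right),
\]
where $u_j\in\bk((\theta))$ comes from the edge and does not depend on $b$.

For any $g\in\bk((\theta))$, the difference $g(\theta)-g(z)$ is divisible by $z-_F\theta$ in $\bk[[\theta,z]][(\theta z)^{-1}]$. The $\fo$-linear map $\sigma_j$ takes this ring to $\fo[(\lambda z)^{-1}]$. Putting $\eta_j=u_j(z)\,\sigma_j(1/(z-_F\theta))$, we obtain
\[
\Phi(b)\equiv\sum_{j\ge1}Q^{j\ell}\,\eta_j\,\Phi'(b)([j]z,z)\pmod{\fo[(\lambda z)^{-1}]}.
\]
Since $(\lambda-[j]z)\eta_j\in\fo[z^{-1}]$, this congruence extends to combinations with coefficients in $\fo[Q]$.

Under the hypothesis of the lemma, the coefficient of $Q^\beta$ on the right side vanishes. So $\Phi(b)_\beta\in\fo[(\lambda z)^{-1}]$, and Lemma~\ref{lem:lambda} removes the denominator $\lambda$. The argument for $\Phi'$ is symmetric.
\end{proof}

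\subsection{The contribution of the ruling}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:pole}}]
Let $\bar D\subset W$ be the closure of the pullback of $D$ to the total space of $N$. Since $x$ is general, $\bar D$ avoids $x$ and $x'$, and the fiber $F$ of $X'\to B$ through $x'$ is a smooth rational curve. Consider the classes
\[
b_0=e(\cO(\bar D)),\qquad b_1=1,\qquad b_2=e(\cO(X')).
\]
Their restrictions to $(x,x')$ are $(0,0)$, $(1,1)$, and $(0,\lambda)$. Suppose for contradiction that $S^X_t(\hat b_i)/S^X_t(1)$ is regular at all divisors of $f$, for $i=0,1,2$.

We first describe $\Phi'$ using Lemma~\ref{lem:vertex}. The divisor $X'$ is nef on $W$. So a connected curve in $X'$ through $x'$ whose class divides $f$ has $N$-degree at most $N\cdot f$. By \eqref{eq:minimal}, it is either constant or of degree one onto $F$. The constant maps contribute a series $\Pi(b)$ of the form $S^{\pt}$. The maps onto $F$ contribute only to $Q^f$, and their moduli stack is $F$ itself, parameterized by the point $0$. There $\kappa=\lambda^{-N\cdot f}$. Consequently, if $b-b_0$ is a combination of $b_1$ and $b_2$ with no $Q^0$ term, then
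\begin{equation}\label{eq:ruling}
\Phi'(b)=\Pi(b)+\frac{D\cdot f}{z\,\lambda^{N\cdot f}}\,Q^f.
\end{equation}

Each of $\Phi(b)$ and $\Pi(b)$ becomes regular after multiplication by a series with constant term $1$. For $\Phi(b)$ this is our assumption, and for $\Pi(b)$ it is Corollary~\ref{cor:point}. Hence, if one of them vanishes at all proper divisors of $\beta$, then its coefficient at $\beta$ is regular.

Start with $b=b_0$, and run through the nonzero proper divisors $\beta$ of $f$ in order of increasing weight. Assume $\Phi(b)$ and $\Phi'(b)$ vanish at $0$ and at all earlier classes. By Lemma~\ref{lem:edge} their coefficients at $\beta$ lie in $\fo[z^{-1}]$. By the previous paragraph they are regular, so they lie in $\fo$. By Lemma~\ref{lem:lambda} they are congruent modulo $\lambda$. We can therefore make both vanish by subtracting $Q^\beta(c_1b_1+c_2b_2)$ from $b$, for suitable $c_1,c_2\in\fo$. This does not affect the earlier classes.

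At the end, both series vanish at all proper divisors of $f$. Then $\Phi'(b)_f\in\fo[z^{-1}]$ by Lemma~\ref{lem:edge}, while $\Pi(b)_f$ is regular. Comparing coefficients of $z^{-1}$ in \eqref{eq:ruling} gives
\[
(D\cdot f)\,\lambda^{-N\cdot f}\in\bk[[\lambda]].
\]
This is impossible, since $N\cdot f>0$ and $p\nmid D\cdot f$.
\end{proof}

\section{Applications}\label{sec:applications}

In this section we prove the theorems stated in the introduction.

\subsection{The criterion}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:criterion}}]
By (1), the Atiyah--Hirzebruch spectral sequence for $R^*(Y)$ degenerates. By (2), every graded piece of the skeletal filtration on $R^0(X)$ is then in the image of $R^0(Y)$. So $R^0(Y)\to R^0(X)$ is surjective. Condition (2) also shows that $H_2(X,\bQ)\to H_2(Y,\bQ)$ is injective.

If the conclusion fails, then Proposition~\ref{prop:pole} applies: for a ruling we use a section, and for a conic bundle and odd $p$ we use the canonical divisor. Take $A$ very ample on $Y$. Choose $e_0$ bounding the $A$-degrees of the finitely many classes in $\NE(X)$ that divide $f$, and then choose $h$ with $p^h\ge h^0(A)\,e_0$. The pole given by Proposition~\ref{prop:pole} contradicts Proposition~\ref{prop:regular}.
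\end{proof}

In even dimension the vanishing cohomology violates (2). For a very general divisor it can be ignored.

\begin{proposition}\label{prop:even}
Let $Y_0$ be a smooth projective variety with no $p$-torsion in its cohomology. Let $X$ be a very general member of a very ample linear system on $Y_0$, of even dimension $n\ge4$, whose vanishing cohomology has indefinite intersection form. Suppose $X$ lifts to a nef divisor in a smooth projective variety $Y$ mapping to $Y_0$. If conditions \textup{(1)} and \textup{(3)} of Theorem~\textup{\ref{thm:criterion}} hold, and \textup{(2)} holds for $2i>n$, then the conclusion of that theorem holds.
\end{proposition}

\begin{proof}
Injectivity on $H_2$ follows from the Lefschetz theorem. So it suffices to extend to $Y$ the coefficients of the series $t$ and $\hat b_i$ of \S\ref{sec:conic}.

Since $X$ is very general, the data $X'$, $B$, $D$, $N$, and $W$ spread out over a smooth variety $U$ dominating the linear system. After a further base change, the classes dividing $f$ are constant. Formula \eqref{eq:t} makes sense in this family and commutes with base change. Thus the coefficients in question are elements of $R^0(X)$ fixed by $\pi_1(U)$, which acts through a subgroup of finite index in the monodromy group.

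By Lefschetz theory, $V=H^n(X,\bZ)/H^n(Y_0,\bZ)$ is torsion free, and $V\otimes\bC$ is an irreducible monodromy representation. If a nonzero vector had finite orbit, the monodromy group would be finite. It would then preserve a definite form, necessarily proportional to the intersection form, contrary to assumption. So $V\otimes R_0$ has no nonzero $\pi_1(U)$-invariants.

The cohomology of $X$ has no $p$-torsion, so its Atiyah--Hirzebruch spectral sequence degenerates. Take an invariant element of $R^0(X)$. Subtracting classes from $Y_0$, which are also invariant, we can move it into skeletal filtration $n$. Its leading term then has zero image in $V\otimes R_0$, so one more subtraction moves it into filtration greater than $n$. It now extends to $Y$ by hypothesis.
\end{proof}

We will check indefiniteness as follows.

\begin{lemma}\label{lem:indefinite}
Let $n\ge4$ be even. Suppose a very ample linear system of $n$-dimensional divisors has a member with a singular point at which the quadratic part has a $4$-dimensional kernel $K$, and the cubic part defines a smooth surface in $\bP(K)$. Then the vanishing cohomology of a smooth member is indefinite.
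\end{lemma}

\begin{proof}
The Milnor lattice of the singular point is that of a sum of four cubes and $n-3$ squares, which has signature $(14,2)$ up to sign. The Milnor fiber embeds in a nearby smooth member. Its cycles are vanishing cycles there, with the same intersection numbers.
\end{proof}

\subsection{Hypersurface sections}

\begin{lemma}\label{lem:blowup}
Let $X\subset Y$ be a smooth divisor of dimension $n$, and let $H\subset Y$ be an effective divisor such that $X\cap H$ is a smooth ample divisor in $X$. Let $\tY$ be the blowup of $Y$ along $X\cap H$, and let $\tX\cong X$ be the strict transform of $X$.
\begin{enumerate}
\item The restriction $H^i(\tY,\bZ)\to H^i(\tX,\bZ)$ is surjective for $i>n$.
\item If $(X-H)|_X$ is nef, then $\tX$ is nef.
\item We have $\tX\cdot C\ge(X-H)\cdot C$ for every irreducible curve $C\subset\tY$ not lying over $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
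By the Lefschetz theorem, every class on $X$ of degree greater than $n$ is pushed forward from $X\cap H$. The exceptional divisor is a $\bP^1$-bundle over $X\cap H$, and meets $\tX$ transversally in a section. Pulling back to the exceptional divisor and pushing forward to $\tY$ gives the extension required in (1).

The normal bundle of $\tX$ is $(X-H)|_X$, which gives (2). Finally, $\tX$ is linearly equivalent to the pullback of $X-H$ plus the strict transform of $H$, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:sections}}]
Apply Lemma~\ref{lem:blowup} to a general $H\in|L_1|$. By the Lefschetz theorem and duality, $X$ and $X\cap H$ have no $p$-torsion in their cohomology. Hence neither does $\tY$. The divisor $\tX$ is nef, and it has degree at least $d-1\ge p$ on every curve through a general point of $\tX$. The restriction from $\tY$ to $\tX$ is surjective in all degrees other than $n$.

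If $n$ is odd, Theorem~\ref{thm:criterion} applies. If $n$ is even, we apply Proposition~\ref{prop:even} to $\tY\to Y$. The vanishing cohomology is indefinite by Lemma~\ref{lem:indefinite}, because a product of at least three very ample line bundles separates $3$-jets.
\end{proof}

\begin{corollary}\label{cor:double}
Let $n\ge3$ be odd. A smooth double cover of $\bP^n$ branched along a hypersurface of degree $2k\ge4$ is not ruled.
\end{corollary}

\begin{proof}
The cover $X$ lies in $Y=\bP_{\bP^n}(\cO\oplus\cO(k))$ with class $2kH+2Y_\infty$, where $H$ is the pullback of a general hyperplane and $Y_\infty$ is a section disjoint from $X$. So $X-H$ has degree at least $2$ on every irreducible curve not contained in $Y_\infty$.

The circle bundle of $H$ on $X$ is the link of an isolated hypersurface singularity in $\bC^{n+2}$, so it is $(n-1)$-connected. Hence the integral cohomology of $X$ in degrees below $n$ is generated by $H$. The same argument and duality show that $X\cap H$ has torsion free cohomology. Now apply Lemma~\ref{lem:blowup} and Theorem~\ref{thm:criterion} with $p=2$.
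\end{proof}

\subsection{Spin Gushel--Mukai varieties}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:spin}}]
Ruledness specializes \cite[Theorem~IV.1.6]{Kollar96}, so it suffices to find one smooth nonruled example for each $n\in\{4,5,6\}$. Put $s=\lfloor(n-1)/2\rfloor\le2$, and choose a linear space $\Gamma\cong\bP^s$ in the spinor tenfold. Let $Y$ be the section by $9-n$ general hyperplanes containing $\Gamma$, and let $X\subset Y$ be the section by a very general quadric containing $\Gamma$. Both are smooth by Bertini's theorem, since $\Gamma$ is cut out by hyperplanes and $2s\le n$.

Let $\tY$ be the blowup of $Y$ along $\Gamma$, with exceptional divisor $\Xi$, and let $H$ be the hyperplane class. The cohomology of $\tY$ is torsion free. The strict transform $\tX$ is a very general member of the very ample system $|2H-\Xi|$. We check the hypotheses of Proposition~\ref{prop:even} with both ambient varieties equal to $\tY$, or those of Theorem~\ref{thm:criterion} if $n=5$, for $p=2$.

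\emph{Cohomology.} For $j\le s$, the Lefschetz theorem identifies $H_{2j}(X,\bZ)$ with the corresponding group of the spinor tenfold. This group is $\bZ$, and is generated by a linear subspace of $\Gamma$. By the blowup formula, every even class on $\tX$ of degree greater than $n$ is therefore pushed forward from $\Xi\cap\tX$. That is a projective subbundle of $\Xi$, so its cohomology extends to $\Xi$. It follows that these classes extend to $\tY$. Classes of degree less than $n$ extend by the Lefschetz theorem.

\emph{Curves.} Since $H-\Xi$ is nef, an irreducible curve $C\not\subset\Xi$ with $\tX\cdot C\le1$ is the strict transform of a line meeting $\Gamma$. We have $-K_{\tY}=(n-1)H-(n-s)\Xi$, so $-K_{\tY}\cdot C=s-1<2$. Thus these curves lie in a proper closed subset of $\tY$, which does not contain the general $\tX$.

\emph{Vanishing cohomology.} Let $n$ be even. The vanishing cohomology of $\tX$ contains that of $X$. The latter is invariant under deformation, so we may use any smooth linear section $Y$. The spinor tenfold has an affine chart $\wedge^2\bC^5$, on which the linear forms are spanned by $1$, the ten coordinates, and the five Pfaffians $\mathrm{pf}_i$. Take $Y$ general through the origin. Let $K$ be a general $4$-dimensional subspace of its tangent space, cut out there by linear forms $y_1,\dots,y_{n-3}$ in the coordinates.

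The Pfaffians cut out $\bP(K)\cap\Gr(2,5)$, which consists of five reduced points. So for general linear forms $l_i$ in the coordinates, the cubic $\sum l_i\,\mathrm{pf}_i$ defines a smooth surface in $\bP(K)$. Lemma~\ref{lem:indefinite} now applies to the quadratic section $\sum y_i^2+\sum l_i\,\mathrm{pf}_i=0$.
\end{proof}

\appendix

\section{Gysin maps}\label{appendix}

In this appendix we prove Proposition~\ref{prop:gysin}. The construction is that of Khan \cite{Khan}, with the vanishing of $K(h)$-local Tate cohomology taking the place of rational coefficients. A version for global Kuranishi charts is developed in \cite{AMS}.

\subsection{Construction}

We use sheaves of $K(h)$-local $R$-modules in the analytic topology. They admit the six operations \cite{Volpe}, which extend to stacks by smooth descent as in \cite[Appendix~A]{Khan}. A separated morphism $g$ of Deligne--Mumford type has finite diagonal. This gives a natural transformation $g_!\to g_*$, compatible with composition, base change, and external products.

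If $g$ is proper, this transformation is an equivalence. To see this, we may assume that the target is a scheme, and factor $g$ through the coarse moduli space. Locally over the coarse space, the source is a quotient by a finite group. The transformation is then the norm map from homotopy orbits to homotopy fixed points, which is an equivalence for $K(h)$-local coefficients \cite{HL}.

For quasi-smooth $g$, deformation to the normal bundle and the Thom isomorphism give a fundamental class $R\to g^!R$; the shift is trivialized by periodicity. It is compatible with composition and base change, and satisfies the self-intersection formula \cite[\S3]{Khan}. These statements use only the six operations, homotopy invariance, and the orientation. We define the Gysin map by taking global sections of
\[
g_*R\simeq g_!R\to g_!g^!R\to R.
\]
Properties (1) and (2) follow.

\subsection{Norms}

By base change, it suffices to prove (3) for the symmetric power $g'\colon[F^k/S_k]\to[U^k/S_k]$. We must show that its Gysin map is the $S_k$-equivariant external power of the Gysin map of $g$. This holds for the equivalence $g_!\simeq g_*$, so only the fundamental class needs discussion.

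Restrict the deformation to the normal bundle of $g$ to the real ray $[0,\infty)\subset\bA^1$, and push $R$ forward with proper supports to $U\times[0,\infty)$. The result is constant over $U\times(0,\infty)$. The fundamental class is the resulting map from the fiber at $0$ to $R$, composed with the Thom isomorphism. The deformation space of $g'$ is the $k$-th symmetric power of that of $g$ over the ray. So the first map is compatible with symmetric powers by the K\"unneth formula. The Thom isomorphism is compatible with them because the orientation is $E_\infty$. This proves (3).

All these identifications are made between maps of module spectra. They therefore persist after localizing at characters. Norms extend to the localization by Lemma~\ref{lem:invertible}.

\subsection{Localization}

Property (4) is the formula of Graber and Pandharipande \cite{GP}, and we follow the proof in \cite{AKLPR}. On $M\setminus F$ the stabilizers are finite. Lemma~\ref{lem:invertible}, applied to the trivial line bundle, shows that the localized cohomology ring of $M\setminus F$ is zero. Its localized Borel--Moore homology is a module over this ring, so it is zero too. Hence the fundamental class of $M$ is the pushforward of a class $\xi$ on $F$.

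Specialize to the derived normal bundle of $F$, which is the total space of the two-term complex $\nu$. The fundamental class of $M$ specializes to the fundamental class of this total space. The latter is the pushforward of $[F]/e(\nu)$ along the zero section, as one sees from a resolution of $\nu$ by vector bundles with nonzero weights. The pushforward of $\xi$ specializes to its pushforward along the zero section. Since pushforward along the zero section is an isomorphism after localization, $\xi=[F]/e(\nu)$. This proves (4). \qed

\end{document}
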